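\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[a4paper,margin=3cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\B}{\mathcal B}
\newcommand{\N}{\mathcal N}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\cO}{\mathcal O}
\newcommand{\T}{\mathcal T_\e}
\newcommand{\bu}{\mathbf u}
\newcommand{\db}{\bar\partial}
\newcommand{\jb}[1]{\langle #1\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

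\title[Global KP-II limit for water waves]{Global-in-time KP-II limit for 3D gravity water waves with large profiles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study three-dimensional gravity water waves over a flat bottom in the Kadomtsev--Petviashvili regime, with amplitude $\e^2$ and wavelengths $\e^{-1}$ and $\e^{-2}$. The initial profiles are Schwartz functions of arbitrary size satisfying zero-mass conditions. We prove that for small $\e$ the solution is global and scatters, and that its profile converges to that of two KP-II flows, uniformly for all times. Existence and convergence were previously known for times of order $\e^{-3}$.

The proof combines low-frequency estimates that are uniform in $\e$, a normal form energy estimate that needs no spatial weights, and a large-data decay and scattering theorem for KP-II.
\end{abstract}

\maketitle

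\section{Introduction}

Long waves on shallow water that travel mainly along one axis are modelled by the KP-II equation. We ask how long this model remains accurate, and whether the waves stay smooth. Consider an ideal irrotational fluid in $\{x\in\R^2,\ -1<y<h(t,x)\}$, with unit gravity and no surface tension. Let $\psi$ be the trace of the velocity potential on the surface, and let $G(h)$ be the Dirichlet--Neumann operator. The equations are
\begin{equation}\label{WW}\tag{WW}
\partial_th=G(h)\psi,\qquad
\partial_t\psi=-h-\frac12|\nabla\psi|^2+\frac{(G(h)\psi+\nabla h\cdot\nabla\psi)^2}{2(1+|\nabla h|^2)} .
\end{equation}
The KP regime corresponds to the initial data
\begin{equation}\label{data}
h(0,x)=\e^2\zeta_0(\e x_1,\e^2x_2),\qquad \psi(0,x)=\e\,\psi_0(\e x_1,\e^2x_2),\qquad 0<\e\ll1 .
\end{equation}
Formally, the surface splits into two counter-propagating waves. Their shapes evolve in the slow time $\tau=\e^3t$ according to
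\begin{equation}\label{KP}\tag{KP}
\pm\partial_\tau\zeta_\pm+\tfrac16\partial_1^3\zeta_\pm+\tfrac12\partial_1^{-1}\partial_2^2\zeta_\pm+\tfrac34\partial_1(\zeta_\pm^2)=0,\qquad
\zeta_\pm(0)=\tfrac12(\zeta_0\pm\partial_1\psi_0).
\end{equation}
Throughout, $\zeta_0$ and $\psi_0$ are real and satisfy
\begin{equation}\label{mass}
\zeta_0\in\partial_1^2\mathcal S(\R^2),\qquad \psi_0\in\partial_1\mathcal S(\R^2).
\end{equation}
They are not assumed to be small.

\subsection{Literature review}
Alvarez-Samaniego and Lannes \cite{AL} justified \eqref{KP} as a limit of \eqref{WW} on bounded intervals of $\tau$, under zero-mass conditions of the same kind as \eqref{mass}. See also \cite{L}, and \cite{MZZ} for surface tension.

Global solutions with small localized data were constructed in infinite depth by Germain, Masmoudi and Shatah \cite{GMS} and by Wu \cite{Wu}. Without localization, Zheng \cite{Z} proved almost global existence, and Ifrim, Pineau and Tataru \cite{IPT} recently proved global existence, both in infinite depth. Over a flat bottom, global existence for small localized data is due to Wang \cite{W}. His theorem requires in particular that the Fourier transform of $h(0)$ be small in $L^\infty$. For \eqref{data} this norm has order $\e^{-1}$, so the theorem does not reach the KP regime.

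The KP-II equation is globally well-posed in $L^2$ by Bourgain \cite{B}. Hadac, Herr and Koch \cite{HHK} proved scattering for data that are small in the critical space $\dot H^{-1/2,0}$, whose norm is $\||\xi_1|^{-1/2}\hat\zeta\|_{L^2}$. The inverse scattering method was developed in \cite{ABF,Wi}, and was used for long-time asymptotics in \cite{Ki}. Grinevich and Novikov \cite{GN} observed that for real potentials the inverse problem needs no smallness. Grinevich \cite{G} proved the same for the direct problem with exponentially decaying potentials. For the defocusing Davey--Stewartson II equation, a similar structure gives large-data scattering \cite{P,NRT}.

Our starting point is Song's work \cite{S} on the high Mach number limit of the ionic Euler--Poisson system, which builds on Guo and Pausader \cite{GP}. Song observes that a phase $H$ with $H\sim r$, $H'\sim1$ and $|H''|\sim r$ near zero frequency gives linear and bilinear estimates that survive the degeneration of a parameter. This allows profiles, rather than solutions, to be compared for all times. The water wave phase has this structure, and we apply the idea to the long-wave parameter $\e$.

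\subsection{Main results}
Set
\[
\Lambda(\xi)=\sqrt{|\xi|\tanh|\xi|},\qquad z=h+i\Lambda\psi,\qquad (S_\e g)(x)=\e^2g(\e x_1,\e^2x_2).
\]
On compact subsets of $\{\xi_1\ne0\}$,
\begin{equation}\label{expand}
\Lambda_\e(\xi):=\e^{-3}\Lambda(\e\xi_1,\e^2\xi_2)=\e^{-2}|\xi_1|+\omega(\xi)+O(\e^2),\qquad
\omega(\xi)=\frac{\xi_2^2}{2|\xi_1|}-\frac{|\xi_1|^3}6 .
\end{equation}
Let $\Pi_\pm$ be the projection to $\pm\xi_1>0$. The profiles of \eqref{WW} and \eqref{KP} are
\[
f^\e(\tau)=S_\e^{-1}e^{it\Lambda}z(t)\big|_{t=\tau/\e^3},\qquad
f^0(\tau)=2e^{i\tau\omega(D)}\big(\Pi_+\zeta_+(\tau)+\Pi_-\zeta_-(\tau)\big).
\]
The first result concerns the limit equation, understood through Duhamel's formula.

\begin{thm}\label{thm1}
Assume \eqref{mass}. Then \eqref{KP} has global solutions $\zeta_\pm\in C(\R;H^\infty)$, and
\[
|\partial_x^\alpha\zeta_\pm(\tau,x)|\le C_{\alpha,\delta}(1+|\tau|+|x|)^{-1+\delta}\qquad\text{for all }\alpha\text{ and all }\delta>0 .
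\]
Moreover $f^0(\tau)$ converges in $L^2\cap\dot H^{-1/2,0}$ as $\tau\to\pm\infty$.
\end{thm}

The second gives global regularity of the water waves.

\begin{thm}\label{thm2}
Assume \eqref{mass}, and let $N$ be a sufficiently large integer. There are $\e_0,C_0>0$, depending on $\zeta_0,\psi_0,N$, such that for $\e\le\e_0$ the problem \eqref{WW}, \eqref{data} has a unique global solution $z\in C(\R;H^{N-3}\cap\dot H^{-1/2})$. It satisfies
\[
\sup_{t\in\R}\|z(t)\|_{\dot H^{-1/2}}\le C_0,\qquad \lim_{\e\to0}\,\sup_{t\in\R}\|z(t)\|_{H^{N-2}}=0,
\]
and $e^{it\Lambda}z(t)$ converges in $H^{N-3}\cap\dot H^{-1/2}$ as $t\to\pm\infty$.
\end{thm}

The third is the limit itself.

\begin{thm}\label{thm3}
For these solutions,
\begin{equation}\label{limit}
\lim_{\e\to0}\,\sup_{\tau\in\R}\|f^\e(\tau)-f^0(\tau)\|_{L^2}=0 .
\end{equation}
In particular, the rescaled scattering states converge to those of \eqref{KP}. If $T_\e=o(\e^{-5})$, then also
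\begin{equation}\label{limit2}
\lim_{\e\to0}\,\sup_{|t|\le T_\e}\Big\|S_\e^{-1}h(t)-\sum_\pm\zeta_\pm(\e^3t,x_1\mp\e t,x_2)\Big\|_{L^2}=0 .
\end{equation}
\end{thm}

\begin{rem}\leavevmode
\begin{itemize}
\item The norm $\|z(0)\|_{\dot H^{-1/2}}$ tends to $\|f^0(0)\|_{\dot H^{-1/2,0}}$, which can be arbitrarily large. The amplitude is small, but the motion need not be close to linear.
\item The restriction on $T_\e$ comes only from the error in the linear phase \eqref{expand}. Passing to profiles removes it.
\item We obtain no rate of convergence and no explicit value of $\e_0$.
\end{itemize}
\end{rem}

\subsection{Sketch of proof}
There are three components.

(1) \emph{The limit equation.} The logarithm of a Fredholm determinant of the Lax operator is superharmonic, so the scattering transform has no singularities. An integration by parts in the spectral variable gives decay, and a modulation analysis turns decay into a finite critical norm.

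(2) \emph{High frequencies.} We use the good unknown and symmetrization \cite{L,AM,ABZ}, and a cubic correction of the energy \cite{AD,HIT}. The endpoint $L^2_tL^\infty_x$ Strichartz estimate fails, which is the obstruction in \cite{Z}. We use instead the $L^p_tL^q_x$ estimates, whose constants are $O(\sqrt q)$, and take $q\sim\log\lambda$ at frequency $\lambda$, as in Yudovich's argument \cite{Y}. This loses a small power of $\lambda$ and nothing in time.

(3) \emph{Low frequencies.} The wave structure of $\Lambda$ gives an analogue of the bilinear estimate of \cite{HHK} that is uniform under the KP scaling. The rescaled KP-II profile solves the low-frequency equation up to $o(1)$, and the linearized equation around it is uniformly stable.

Section 2 contains the linear and bilinear estimates. Sections 3, 4 and 5 prove the three theorems. The Appendix contains the multilinear calculus.

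\section{Preliminary}

Fix an even smooth cutoff $\chi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For dyadic $\lambda$, let $P_{\le\lambda}=\chi(|D|/\lambda)$, $P_{>\lambda}=1-P_{\le\lambda}$ and $P_\lambda=P_{\le\lambda}-P_{\le\lambda/2}$. The operators $P^0_\lambda$ are defined with $|D_1|$ in place of $|D|$. Exponents and Sobolev indices written $C$ or $M$ are independent of $N$. Implicit constants may depend on $N$. We put $s=3N/4$.

\subsection{Reformulation of (WW)}
Write $z^+=z$, $z^-=\bar z$ and $\bu=(h,\nabla\psi)$. With $e=\eta/|\eta|$ and the smooth function $c(\eta)=\Lambda(\eta)/|\eta|\sim\jb\eta^{-1/2}$, we have
\begin{equation}\label{uz}
\hat\bu(\eta)=\sum_\pm\beta_\pm\widehat{z^\pm}(\eta),\qquad \beta_\pm=\tfrac12\big(1,\pm e/c(\eta)\big).
\end{equation}
By Lemma \ref{DN},
\begin{equation}\label{zeq}
(\partial_t+i\Lambda)z=\N=\dv F+i\Lambda F',
\end{equation}
where $F,F'$ are function series in $\bu$, in the sense of the Appendix, starting at degree two. Subscripts denote degrees. The quadratic part is \cite{L,W}
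\begin{equation}\label{N2}
\N_2=-\dv(h\nabla\psi)-\Lambda^2(h\Lambda^2\psi)+\tfrac i2\Lambda\big((\Lambda^2\psi)^2-|\nabla\psi|^2\big).
\end{equation}
It is a finite sum of terms $m_0(D)[m_1(D)z^\pm\,m_2(D)z^\pm]$, with $|m_0|\lesssim|\xi|$ and $|m_1|+|m_2|\lesssim\jb\xi^{1/2}$. We regard it as a symmetric real-bilinear map. For a bounded interval $I$, set
\[
\B_I(v,v')(t)=\int_{I\cap(-\infty,t]}e^{-i(t-t')\Lambda}\N_2(v,v')(t')\,dt' .
\]

\subsection{Dispersive estimates}
With $\mathsf t=\tanh r$, one computes
\[
4\Lambda^3\Lambda''=-\big(\mathsf t-r(1-\mathsf t^2)\big)^2-4r^2\mathsf t^2(1-\mathsf t^2)<0 .
\]
Together with the expansions at $0$ and $\infty$, this gives
\begin{equation}\label{wave}
\Lambda'(r)\sim\jb r^{-1/2},\qquad -\Lambda''(r)\sim r\jb r^{-5/2}.
\end{equation}
Hence, if three frequencies with sum zero have lengths $r_1\le r_2\le r_3$, then for all signs
\begin{equation}\label{res}
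|\Lambda(r_1)\pm\Lambda(r_2)\pm\Lambda(r_3)|\ge\Lambda(r_1)+\Lambda(r_2)-\Lambda(r_1+r_2)\gtrsim r_1r_2^2\jb{r_2}^{-5/2}.
\end{equation}

\begin{lem}\label{linear}
Let $3\le q<\infty$, $\frac1p+\frac1q=\frac12$ and $\mu\lesssim\lambda$. Then
\begin{align}
\|e^{-it\Lambda}P_\lambda g\|_{L^\infty}&\lesssim\jb\lambda^{3/2}|t|^{-1}\|g\|_{L^1},\label{disp}\\
\|e^{-it\Lambda}P_\lambda g\|_{L^p_tL^q_x}&\lesssim\sqrt q\,\jb\lambda^{3/4}\|g\|_{L^2},\label{str}\\
\|e^{-it\Lambda}P_\mu g\cdot e^{-it\Lambda}P_\lambda g'\|_{L^2_{t,x}}&\lesssim(\mu/\lambda)^{1/2}\jb\lambda^C\|g\|_{L^2}\|g'\|_{L^2}.\label{bil}
\end{align}
\end{lem}

\begin{proof}
Estimate \eqref{disp} is in \cite[Section 2]{W}. It gives \eqref{str} by the $TT^*$ argument, because convolution with $|t|^{-2/p}$ maps $L^{p'}$ to $L^p$ with norm $O(q)$ \cite[Theorem 4.3]{LL}.

For $\mu\sim\lambda$, \eqref{bil} follows from \eqref{str} with $q=4$. For $\mu\ll\lambda$, Cauchy--Schwarz reduces it to a bound for
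\[
\int_{|\eta|\sim\mu}\delta_0\big(\tau-\Lambda(\eta)-\Lambda(\xi-\eta)\big)\,d\eta,\qquad|\xi|\sim\lambda .
\]
Let $\vartheta$ be the angle between $\eta$ and $\xi$. By \eqref{wave}, the radial derivative of $\Lambda(\eta)+\Lambda(\xi-\eta)$ is
\[
\Lambda'(|\eta|)-\Lambda'(|\xi-\eta|)\cos\angle(\eta,\xi-\eta)\gtrsim\jb\lambda^{-5/2}(\lambda^2+\sin^2\vartheta).
\]
So the integral is $\lesssim\jb\lambda^{5/2}\mu\int(\lambda^2+\sin^2\vartheta)^{-1}d\vartheta\lesssim\jb\lambda^{5/2}\mu/\lambda$.
\end{proof}

We use the spaces $U^2$ and $V^2$ of right-continuous functions $\R\to L^2$. The space $U^2$ is atomic, and its atoms are the step functions whose values satisfy $\sum\|g_j\|_{L^2}^2\le1$. A nonzero value near $-\infty$ is allowed. The $V^2$ norm is the supremum norm plus the $2$-variation. Let $Q_{<L}=\chi(D_t/L)$ and $Q_{\ge L}=1-Q_{<L}$. We recall the following from \cite[Section 2]{HHK}.
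\begin{enumerate}
\item[(U1)] $U^2\subset V^2$. Bounded operators on $L^2$, time cutoffs $1_{[a,b)}$ and $Q_{<L}$ act boundedly on both spaces. Stopping at time $T$, that is $f\mapsto f(\min(t,T))$, does not increase the $U^2$ norm.
\item[(U2)] If $n\in L^1L^2$, then $\|\int_{-\infty}^tn\|_{U^2}\lesssim\sup_{\|f\|_{V^2}\le1}|\int\jb{n,f}\,dt|$.
\item[(U3)] $\|Q_{\ge L}f\|_{L^2L^2}\lesssim\min\big(L^{-1/2}\|f\|_{V^2},\,L^{-1}\|\partial_tf\|_{L^2L^2}\big)$.
\item[(U4)] If $\|f\|_{V^2}\le1$, then $f=\sum_{j\ge0}f_j$, where $f_j$ is a step function with $O(4^j)$ steps and values of size $O(2^{-j})$.
\end{enumerate}
By (U2) and (U3), if $n\in L^2L^2$ has only time frequencies of size at least $2L$, then for every bounded interval $I$
\begin{equation}\label{osc}
\Big\|\int_{-\infty}^t1_In\Big\|_{U^2}\lesssim L^{-1/2}\|n\|_{L^2L^2}.
\end{equation}

A \emph{wave} is a function $v=e^{\mp it\Lambda}f(t)$, with a specified sign. We write $\|v\|_U=\|f\|_{U^2}$, $\|v\|_V=\|f\|_{V^2}$ and $\D v=e^{\mp it\Lambda}\partial_tf$. The operators $Q$ and stopping act on $f$. By summing over atoms, \eqref{str} and \eqref{bil} hold for waves with the norm $\|\cdot\|_U$. By (U4), \eqref{str} holds with $\|\cdot\|_V$ for each fixed $q$. For $\mu\lesssim\lambda$ we also get
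\begin{equation}\label{bilV}
\|P_\mu v\,P_\lambda v'\|_{L^2_{t,x}}\lesssim(\mu/\lambda)^{2/5}\jb\lambda^C\|v\|_V\|v'\|_V .
\end{equation}
Indeed, by \eqref{bil} and the $L^4$ estimate, the pieces $j,j'$ in (U4) contribute at most a constant times $\jb\lambda^C\min((\mu/\lambda)^{1/2},2^{-(j+j')/2})$.

We need two norms for waves $v=e^{-it\Lambda}f$, and one for KP-II profiles:
\begin{gather*}
\|v\|_X^2=\sum_\lambda(\lambda^{-1/2}+\lambda^s)^2\|P_\lambda v\|_U^2,\qquad
\|v\|_{\tilde X}^2=\sum_\lambda(\lambda^{-1/4}+\lambda^s)^2\|P_\lambda v\|_U^2,\\
\|f\|_{X_0}^2=\sum_\lambda\lambda^{-1}\|P^0_\lambda f\|_{U^2}^2 .
\end{gather*}
Our solutions will be bounded in $X$ and small in $\tilde X$. By (U2), the Duhamel integral maps $L^1(H^s\cap\dot H^{-1/2})$ to $X$.

\subsection{Bilinear multiplier theory}
The next lemma adapts the modulation argument of \cite[Section 3]{HHK}.

\begin{lem}\label{tri}
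Let $v_2,v_3$ be waves of frequency $\sim\lambda$, with $\|v_2\|_V,\|v_3\|_V\le1$ and $v_3$ compactly supported in time. Let $v_1=\sum_{\mu\lesssim\lambda}v_{1,\mu}$, where $v_{1,\mu}$ is a wave of frequency $\sim\mu$. Suppose that either $\gamma=1$, or $0<\gamma<1$ and
\[
\|v_2\|_{L^6L^3}+\lambda^{-3/2}\|\D v_2\|_{L^2L^2}\lesssim\gamma .
\]
Put $L_\mu=c_0\mu\lambda^2\jb\lambda^{-5/2}$ with $c_0$ small. Then
\begin{equation}\label{tri1}
\Big|\iint v_1v_2v_3\Big|\lesssim\gamma^{1/5}\jb\lambda^C\Big[\Big(\sum_\mu\|Q_{\ge L_\mu}v_{1,\mu}\|_{L^2L^2}^2\Big)^{1/2}+\lambda^{-3/2}\sum_\mu\Big(\frac\lambda\mu\Big)^{1/5}\|v_{1,\mu}\|_V\Big].
\end{equation}
\end{lem}

\begin{proof}
In the term of index $\mu$, use the threshold $L_\mu$. By \eqref{res}, the product of the three low-modulation parts has integral zero. So the integral equals
\[
\iint\Big(\sum_\mu Q_\ge v_{1,\mu}\Big)v_2v_3+\sum_\mu\iint Q_<v_{1,\mu}\,v_2\,Q_\ge v_3+\sum_\mu\iint Q_<v_{1,\mu}\,Q_\ge v_2\,Q_<v_3 .
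\]
For the first term use orthogonality and
\[
\|v_2v_3\|_{L^2L^2}\le\|v_2\|_{L^6L^3}\|v_3\|_{L^3L^6}\lesssim\gamma\jb\lambda^C .
\]
In the other terms put the high-modulation factor in $L^2L^2$. By (U3), \eqref{str} and \eqref{bilV}, the summands are bounded by $\jb\lambda^C(\mu\lambda^2)^{-1/2}\|v_{1,\mu}\|_V$ times, respectively,
\[
\min\big((\mu/\lambda)^{2/5},\gamma\big)\qquad\text{and}\qquad(\mu/\lambda)^{2/5}\min\big(1,\gamma(\lambda/\mu)^{1/2}\big).
\]
Both factors are $\lesssim\gamma^{1/5}(\mu/\lambda)^{3/10}$.
\end{proof}

By the first bound in (U3), the bracket in \eqref{tri1} satisfies
\begin{equation}\label{tri2}
[\,\cdots]\lesssim\jb\lambda^C\lambda^{-1}\Big(\sum_\mu\mu^{-1}\|v_{1,\mu}\|_V^2\Big)^{1/2}.
\end{equation}
If $\lambda\gtrsim1$ and $v_{1,\mu}=P_\mu v$, the second bound in (U3) also gives $[\,\cdots]\lesssim\lambda^C\|v\|_\sharp$, where
\begin{equation}\label{sharp}
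\|v\|_\sharp=\sum_\mu(1+\mu^{-1/5})\|P_\mu v\|_V+\Big(\sum_{\mu\le1}\mu^{-2}\|P_\mu\D v\|_{L^2L^2}^2\Big)^{1/2}.
\end{equation}
This second bound avoids the critical weight $\mu^{-1/2}$.

\begin{cor}\label{bilX}
Uniformly in $I$, we have $\|P_{\le1}\B_I(v,v')\|_X\lesssim\|v\|_X\|v'\|_X$.
\end{cor}

\begin{proof}
Use (U2), \eqref{tri1} with $\gamma=1$, and \eqref{tri2}. The cutoff $1_I$ is placed on $v_3$.

Suppose first that the output frequency $\nu\le1$ is comparable to the larger input frequency $\lambda$, say that of $v'$. The factor $\nu$ from $m_0$ cancels $\lambda^{-1}$. The $U$ norm of this piece is thus $\lesssim\|v\|_X\|P_\lambda v'\|_U$, which is square summable with the weight $\lambda^{-1/2}$.

Otherwise the input frequencies are $\lambda\sim\lambda'\gg\nu$. Take test waves $\phi_\nu$ with $\sum\|\phi_\nu\|_V^2\le1$. The low-frequency factors then satisfy $\|v_{1,\nu}\|_V\lesssim\nu^{-1/2}\cdot\nu\|\phi_\nu\|_V$. The total is
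\[
\lesssim\sum_{\lambda\sim\lambda'}\jb\lambda^C\lambda^{-1}\|P_\lambda v\|_U\|P_{\lambda'}v'\|_U\lesssim\|v\|_X\|v'\|_X.\qedhere
\]
\end{proof}

For a profile $f$, put $\zeta_\pm[f]=\Re(\Pi_\pm e^{-i\tau\omega(D)}f)$ and
\[
\B^0_I(f,f)(\tau)=\sum_\pm\mp\frac32\int_{I\cap(-\infty,\tau]}e^{i\tau'\omega(D)}\Pi_\pm\partial_1\big(\zeta_\pm[f]^2\big)\,d\tau' .
\]
Then \eqref{KP} on $[0,T]$ reads $f^0=f^0(0)+\B^0_{[0,T]}(f^0,f^0)$. Free KP-II waves satisfy the $L^4_{t,x}$ estimate and \eqref{bil}, with $P^0$ in place of $P$ and no factors $\jb\lambda$. Their resonance function has modulus $\gtrsim|\xi_1\eta_1(\xi_1-\eta_1)|$. These facts are in \cite{HHK}. With them, the proof above for $\gamma=1$ gives the estimate of \cite{HHK}:
\begin{equation}\label{bil0}
\|\B^0_I(f,f')\|_{X_0}\lesssim\|f\|_{X_0}\|f'\|_{X_0}.
\end{equation}

\section{Proof of Theorem \ref{thm1}}

The notation introduced in this section is local to it. For $u(t)=\frac32\zeta_\pm(\pm6t)$ the problem becomes
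\begin{equation}\label{kp}
\partial_tu+\partial_1^3u+3\partial_1^{-1}\partial_2^2u+3\partial_1(u^2)=0,\qquad u(0)=u_0=\partial_1\phi_0,\quad\phi_0\in\partial_1\mathcal S .
\end{equation}
For $k=k_1+ik_2\in\C$, let $\partial,\db$ be the complex derivatives in $k$, and let $dk$ be area measure. Put
\begin{gather*}
\theta=ikx_1-k^2x_2+4ik^3t,\qquad \xi=(-2k_1,4k_1k_2),\qquad\sigma=-\frac{\sgn k_1}{2\pi},\\
e_k=e^{\bar\theta-\theta}=e^{i(x\cdot\xi-8t\Re k^3)} .
\end{gather*}
We have $|k_1||k|\lesssim\jb\xi^2$ and $|\Re k^3|\lesssim\jb k\jb\xi^3$. The first bound implies
\begin{equation}\label{annulus}
\int_{R\le|k|\le2R}\jb\xi^{-4}dk\lesssim1\qquad(R\ge1).
\end{equation}

\subsection{The direct problem}
Here $t=0$. The operator $L_k=\partial_2-\partial_1^2-2ik\partial_1$ has the fundamental solution
\[
g_k(x)=\frac1{2\pi}\int_\R e^{i\alpha x_1-\alpha(\alpha+2k)x_2}\big(1_{x_2>0}-1_{\alpha(\alpha+2k_1)<0}\big)\,d\alpha .
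\]
Thus $e^\theta g_k$ is the heat kernel plus $\sigma\int_{-\bar k}^ke^{i\ell x_1-\ell^2x_2}d\ell$, and it is real. It follows that, for $k_1\neq0$,
\begin{equation}\label{green}
\bar g_k=\bar e_kg_k=g_{-\bar k},\qquad\db g_k=\sigma e_k,\qquad\partial g_k=\sigma-(ix_1-2kx_2)g_k .
\end{equation}
Let $K_kr=g_k*(u_0r)$, acting on $\mathcal H=L^2(\jb x^{-20}dx)$.

\begin{lem}\label{direct}
The operators $1-K_k$ have uniformly bounded inverses. Put
\[
m=(1-K_k)^{-1}1,\qquad b(k)=\int\bar e_ku_0m\,dx,\qquad q=\sigma b .
\]
Then $m$ is continuous in $k$, it solves $\db m=qe_k\bar m$, and $-2ik(m-1)\to\phi_0$ as $k\to\infty$. Moreover $q(-\bar k)=-\overline{q(k)}$, and for all $n$ and $\delta>0$,
\begin{equation}\label{bdecay}
|b(k)|+\jb k^{-1}|\nabla b(k)|\lesssim\jb k^{-2+\delta}\jb\xi^{-n}\qquad(k_1\ne0).
\end{equation}
\end{lem}

For exponentially decaying $u_0$, invertibility is the theorem of \cite{G}. We give a proof for Schwartz potentials.

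\begin{proof}
\emph{Step 1: the operators $K_k$.} We have $g_k(x)=g_{k_1}(x_1-2k_2x_2,x_2)$, and by Plancherel
\[
\int|g_k|^2dx_1\le\int e^{-2|x_2\alpha(\alpha+2k_1)|}d\alpha\lesssim|x_2|^{-1/2}.
\]
By dominated convergence, $k_1\mapsto g_{k_1}\in L^2(\jb{x_2}^{-2}dx)$ is continuous and vanishes at infinity, so its range is precompact. Also $\jb{x_1+2k_2x_2}^{-1}\to0$ a.e.\ as $|k_2|\to\infty$. Hence $k\mapsto\jb xg_k\in\mathcal H$ is continuous on $\C$ and vanishes at infinity.

Since $\|K_k\|_{HS}\lesssim\|g_k\|_{\mathcal H}$, the same holds for $K_k$ in the Hilbert--Schmidt norm. By \eqref{green}, $K_k$ is $C^1$ for $k_1\ne0$, with $\|\nabla_kK_k\|_{HS}\lesssim\jb k$.

\emph{Step 2: invertibility.} The function $\Delta(k)=\det_2(1-K_k)$ is continuous and tends to $1$ at infinity. It is real by the first identity in \eqref{green}. If $k_1=0$, then $g_k$ is supported in $x_2\ge0$, so $\tr K_k^j=0$ for $j\ge2$ and $\Delta(k)=1$.

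Suppose $k_1\ne0$ and $\Delta(k)\ne0$. By \eqref{green}, $(1-K_k)^{-1}e_k=e_k\bar m$, and $\db K_k$ is the rank-one operator $r\mapsto\sigma e_k\int\bar e_ku_0r$. Therefore $\db m=\sigma be_k\bar m$, and
\begin{gather*}
\db\log|\Delta|=-\tr\big[((1-K_k)^{-1}-1)\db K_k\big]=-\sigma\int u_0(\bar m-1)\,dx,\\
\partial\db\log|\Delta|=-\sigma^2|b|^2\le0 .
\end{gather*}
So if $\Delta>0$ on $\C$, the minimum principle in the two half-planes gives $\Delta\ge1$.

Now replace $u_0$ by $au_0$, with $0\le a\le1$. The set of $a$ for which $\Delta>0$ on $\C\cup\{\infty\}$ is open and contains $0$. It is closed by the bound $\Delta\ge1$. Hence it contains $1$, and the inverses are uniformly bounded by compactness.

\emph{Step 3: bounds.} Let $\varphi\in\mathcal S$. The symbol of $L_k$ has modulus $\gtrsim|\eta_1(\eta_1+2k_1)|+|\eta_2+2k_2\eta_1|$. Bound this from below by the geometric mean with weights $(1-\delta,\delta)$ if $|k_1|\ge\max(1,|k_2|)$, and with weights $(\delta/3,1-\delta/3)$ otherwise. Integrating first in $\eta_2$, we obtain $\|g_k*\varphi\|_{L^\infty}\lesssim\jb k^{\delta-1}$. By \eqref{green}, also $|\nabla_kg_k*\varphi|\lesssim\jb k^\delta\jb x$.

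Let $r$ solve $r=K_kr+g_k*\varphi$. Differentiating this equation and using induction on $|\alpha|$ gives
\[
\|\partial_x^\alpha r\|_{\mathcal H}+\jb k^{-1}\|\nabla_k\partial_x^\alpha r\|_{\mathcal H}\lesssim\jb k^{\delta-1}.
\]
The choice $\varphi=u_0$ gives $r=m-1$. This proves \eqref{bdecay} for $|k|\le1$ and the continuity of $m(x,\cdot)$. In particular the $\db$ equation holds across $k_1=0$.

For $|k|\ge1$ choose $\varphi=(\partial_2-\partial_1^2-u_0)\phi_0$. Then $m=1+(r-\phi_0)/(2ik)$, so
\[
b(k)=\int e^{-ix\cdot\xi}\Big(u_0-\frac{\partial_1(\phi_0^2)}{4ik}+\frac{u_0r}{2ik}\Big)dx .
\]
Since $u_0\in\partial_1^2\mathcal S$ and $|\xi_1|\lesssim\jb\xi^2/|k|$, we get \eqref{bdecay}. The symmetry of $q$ follows from $g_{-\bar k}=\bar g_k$.
\end{proof}

\subsection{The inverse problem and decay}
We use a standard fact on generalized analytic functions \cite{V}. If $a,g\in L^1\cap L^\infty(\C)$, then $\db n=a\bar n+g$ has a unique continuous solution vanishing at infinity, and
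\[
\|n\|_{L^\infty}\le C(\|a\|_{L^1\cap L^\infty})\|g\|_{L^1\cap L^\infty}.
\]
Indeed, with $w=\db^{-1}(1_{n\ne0}\,a\bar n/n)$ one has $n=e^w\db^{-1}(e^{-w}g)$. This gives the bound, and the method of continuity gives existence.

For all $(t,x)$, let $m$ and $m^*$ be the solutions of
\[
\db m=qe_k\bar m,\qquad\db m^*=\overline{qe_km^*},\qquad m,m^*\to1\quad(k\to\infty).
\]
By \eqref{annulus} and \eqref{bdecay}, $\jb k\jb\xi^nq$ is integrable, bounded and vanishes at infinity, for every $n$. Hence the derivatives $\partial_t^j\partial_x^\alpha(m-1)$ with $j\le1$ exist, are uniformly bounded, and vanish at $k=\infty$. By the Cauchy formula,
\[
-2ik(m-1)\to\phi:=-\frac{2i}\pi\int qe_k\bar m\,dk\qquad(k\to\infty),
\]
together with all $x$-derivatives. All $x$-derivatives of $\phi$ are uniformly bounded. Uniqueness gives $m(-\bar k)=\overline{m(k)}$, so $\phi$ is real. Lemma \ref{direct} gives $\phi(0)=\phi_0$. Set $u=\partial_1\phi$.

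We check the equation by the dressing argument of \cite{ABF}. The function $\Psi=e^\theta m$ solves $\db\Psi=q\bar\Psi$. So do
\[
(\partial_2-\partial_1^2-u)\Psi\qquad\text{and}\qquad\big(\partial_t+6\partial_1\partial_2-2\partial_1^3+3(\partial_2\phi-\partial_1u)\big)\Psi,
\]
since these operators are real and independent of $k$. Divided by $e^\theta$, they equal $(L_k-u)m$ and
\[
\big(\partial_t+6\partial_1\partial_2-2\partial_1^3+6ik(\partial_2-\partial_1^2)+3(\partial_2\phi-\partial_1u)\big)m .
\]
Both tend to zero as $k\to\infty$, so both vanish. Thus $\Psi$ is annihilated by $\partial_2-\partial_1^2-u$ and by $\partial_t+4\partial_1^3+6u\partial_1+3(\partial_1u+\partial_2\phi)$. Their commutator is multiplication by $\partial_tu+\partial_1^3u+6u\partial_1u+3\partial_2^2\phi$. Since $\Psi\ne0$ for large $k$, this function is zero.

\begin{lem}\label{decay}
For all $\alpha$ and $\delta>0$, we have $|\partial_x^\alpha u(t,x)|\lesssim(1+|t|+|x|)^{-1+\delta}$.
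\end{lem}

\begin{proof}
All derivatives of $u$ in $x$ are bounded. By interpolation on unit balls, it suffices to treat $\alpha=0$ and $A:=|t|+|x|\ge2$. We have
\[
\db(m^*\partial_1m)=2\Re\big(qe_km^*\overline{\partial_1m}\big)+i\xi_1qe_k\bar mm^* .
\]
Integrate over large discs and take imaginary parts. This gives
\[
u=\frac2{\pi^2}\Re\int e_k\,\Gamma\,dk,\qquad\Gamma=|k_1|\,b\,\bar m\,m^* .
\]
The factor $|k_1|b$ is Lipschitz on $\C$.

Now $\partial e_k=-\theta'e_k$, where $\theta'=ix_1-2kx_2+12ik^2t$. Let $r_1,r_2$ be the roots of $\theta'$, and put $d_j=\min(1,|k-r_j|)$, with $d_j=1$ for a missing root. Let $d=\min(d_1,d_2)$. Since $|k-r_j|\gtrsim d_j\jb{r_j}/\jb k$, we have
\[
|\theta'|\gtrsim A\jb k^{-2}d_1d_2,\qquad|\theta''/\theta'|\le2/d .
\]
If there are two roots, then $\Re(r_1+r_2)=0$. So in all cases $\min(1,|k_1|)\le\max(d_1,d_2)$. Using \eqref{bdecay} and the boundedness of $\partial\bar m$, we obtain
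\[
\frac{|\partial\Gamma|}{|\theta'|}+\frac{|\Gamma|}{d\,|\theta'|}\lesssim A^{-1}\jb k^\delta\jb\xi^{-4}\Big(\frac1{d^2}+\frac{|\partial m^*|}d\Big).
\]
Here $\partial m^*$ is uniformly bounded in $L^4$, by boundedness of the Beurling transform.

Insert a cutoff to $\{|k|\lesssim A,\ d\gtrsim1/A\}$ whose gradient is $O(1/d)$. The discarded part of the integral is $O(A^{-1})$. In the rest, integrate by parts once. By \eqref{annulus}, the result is $O(A^{-1+\delta}\log A)$.
\end{proof}

\subsection{Scattering}
By Lemma \ref{decay}, $u\in C(\R;L^4)$ and $u^2\in C(\R;H^n)$, with $\|u^2\|_{H^n}\lesssim\jb t^{-1+\delta}$ for all $n$ and $\delta>0$. Test the equation against free solutions with Fourier transform in $C_c^\infty(\{\xi_1\ne0\})$. Such functions are dense in $L^{4/3}$, so $u$ satisfies Duhamel's formula for \eqref{kp}. Hence
\[
u\in C(\R;H^\infty),\qquad\|\partial_1^{-1}u(t)\|_{H^n}\lesssim\jb t^\delta .
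\]
The usual energy identity gives conservation of $\|u\|_{L^2}$ and uniqueness in this class.

For $T\ge2$, let $f_T$ be the part of the Duhamel integral for the profile of $u$ that comes from $[T,2T]$. We claim that, for some $c>0$,
\begin{equation}\label{incr}
\|f_T\|_{X_0}+\|f_T\|_{L^\infty L^2}\lesssim T^{-c}.
\end{equation}
Take $a=1/100$ and $\delta=a/10$. Let $\tilde u$ be a smooth localization of $u$ to $T^{-a}\lesssim|\xi_1|\lesssim T^a$ and $t\sim T$, with time cutoff equal to $1$ on $[T,2T]$. On that interval,
\[
\|u^2-\tilde u^2\|_{L^1H^1}\lesssim T^{-a+2\delta},\qquad\|\tilde u^2\|_{L^1L^2}\lesssim T^{2\delta}.
\]
So we may replace $u$ by $\tilde u$ and discard the output frequencies $|\xi_1|\lesssim T^{-a}$, at a cost $O(T^{-a/2+2\delta})$.

There remain $O(\log T)$ dyadic output frequencies, and for these the resonance function is $\gg L:=c_0T^{-3a}$. With the wave notation applied to the KP-II flow,
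\[
\|\tilde u^2\|_{L^2L^2}+\|\D\tilde u\|_{L^2L^2}\lesssim T^{-1/2+2\delta},\qquad\|\tilde u\|_V\lesssim T^\delta .
\]
For a test wave $v$ at such a frequency, with $\|v\|_V\le1$, (U3) and the $L^4$ estimate give
\[
\Big|\iint\tilde u^2v\Big|=\Big|\iint\tilde u^2Q_{\ge L}v+\iint Q_{\ge L}\tilde u\,(\tilde u+Q_{<L}\tilde u)\,Q_{<L}v\Big|\lesssim L^{-1}T^{-1/2+3\delta}.
\]
The derivative and the weight cost at most $T^a$. So (U2) proves \eqref{incr}.

Summing over dyadic $T$, and arguing likewise for negative times, proves Theorem \ref{thm1}. It also shows that
\begin{equation}\label{f0}
f^0(\max(\tau,0))\in X_0,\qquad\{f^0(\tau):\tau\in\R\}\text{ is precompact in }L^2 .
\end{equation}

\section{Proof of Theorem \ref{thm2}}

By time reversal, we consider only $t\ge0$. A solution on $[0,T]$ is extended to $\R$ by the free flow, so that $\D z=1_{[0,T]}\N$. The main a priori estimate does not involve $\e$.

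\begin{prop}\label{apriori}
There is $\kappa_0>0$ with the following property. Let $z\in C([0,T];H^{N-5})$ be a solution with $z(0)\in H^N\cap\dot H^{-1/2}$, and suppose that
\[
\kappa:=\|z\|_{\tilde X}+\|z(0)\|_{H^N}\le\kappa_0 .
\]
Then, uniformly in $T$,
\begin{gather}
\|z\|_{L^\infty H^{N-2}}\lesssim\kappa,\label{energy}\\
\|z-e^{-it\Lambda}z(0)-P_{\le1}\B_{[0,T]}(z,z)\|_X\lesssim\kappa^2 .\label{reduce}
\end{gather}
\end{prop}

We prove it in Subsections 4.1--4.3, using the notation of the Appendix. Let $R_\ell$ be the multiplier $e^{i\ell\arg\eta}$. By \eqref{str} and \eqref{uz}, uniformly in $\ell\in\mathbb Z$ and $q\ge3$,
\begin{equation}\label{S}
\big\|\,\|(\bu,R_\ell z^\pm)\|_{q,s-5}\big\|_{L^p_t}\lesssim\sqrt q\,\kappa,\qquad\tfrac1p+\tfrac1q=\tfrac12 .
\end{equation}
Lemma \ref{holder}(b) with $q_1=q_2=4$ then gives $\|\N\|_{L^2\dot H^{-1}}\lesssim\kappa^2$. Consequently,
\begin{equation}\label{zsharp}
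\|z\|_\sharp\lesssim\kappa,\qquad\|P_\rho z\|_\sharp\lesssim\rho^{-s}\kappa\quad(\rho\ge1).
\end{equation}

\subsection{Reduction to a scalar equation}
Let $\Lambda_*$ be a smooth positive even symbol equal to $\Lambda$ for $|\xi|\ge1$. Define
\begin{gather*}
B=\frac{G(h)\psi+\nabla h\cdot\nabla\psi}{1+|\nabla h|^2},\qquad V=\nabla\psi-B\nabla h,\qquad a=1+\partial_tB+V\cdot\nabla B,\\
J=\big(1+\Lambda_*^{-1}(G(h)-\Lambda^2)\Lambda_*^{-1}\big)^{1/2},\qquad S=J\Lambda_* .
\end{gather*}
By Lemmas \ref{calc} and \ref{DN}, $a^{\pm1/2}$ and $J^{\pm1}$ belong to $\cO^0$. Also $J^*=J$ and $S^*S=G(h)+\Lambda_*^2-\Lambda^2$. With the truncation $T$ of \eqref{trunc}, put
\[
Z=P_{>1}z+T_{\sqrt a}h+i(T_S\psi-T_{SB}h).
\]
This is a function series in $\bu$, because $\psi$ enters only at frequencies $|\xi|\ge1$.

\begin{lem}\label{scalar}
There are $\cL\in\cO^1$, $\cL'\in\cO^0$ and a balanced function series $R$ such that
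\begin{equation}\label{Zeq}
(\partial_t+i\Lambda)Z=T_\cL Z+T_{\cL'}\bar Z+R .
\end{equation}
Moreover $\cL+V\cdot\nabla\in\cO^{1/2}$, and $\cL+\cL^*$ is a null element of $\cO^0$.
\end{lem}

\begin{proof}
The shape derivative formula \cite[Chapter 3]{L} states that
\[
d_h\big(G(h)\psi\big)\dot h=-G(h)(B\dot h)-\dv(V\dot h).
\]
In terms of $\dot\varphi=\dot\psi-B\dot h$, the linearization of \eqref{WW} is therefore
\[
\partial_t\dot h+\dv(V\dot h)=G(h)\dot\varphi,\qquad\partial_t\dot\varphi+V\cdot\nabla\dot\varphi=-a\dot h .
\]
Set $y_1=\sqrt a\,\dot h$ and $y_2=S\dot\varphi$. Commutators and time derivatives of series are null. So, up to null operators in $\cO^0$ applied to $y_1$ and $y_2$,
\[
(\partial_t+V\cdot\nabla)y_1=\sqrt aS^*y_2-\sqrt a(\Lambda_*^2-\Lambda^2)\dot\varphi,\qquad(\partial_t+V\cdot\nabla)y_2=-S\sqrt a\,y_1 .
\]
The operators $\sqrt aS^*$ and $S\sqrt a$ differ by commutators from their mean $\Sigma$, which is self-adjoint. Hence $\dot Z=y_1+iy_2$ satisfies
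\begin{equation}\label{lin}
\partial_t\dot Z-\cL\dot Z-\cL'\overline{\dot Z}=-\sqrt a(\Lambda_*^2-\Lambda^2)\dot\varphi,
\end{equation}
where $\cL+V\cdot\nabla+i\Sigma$ and $\cL'$ are null elements of $\cO^0$. This gives the stated properties of $\cL$, and $\cL_0=-i\Lambda_*$. Once time derivatives are replaced using the equations, \eqref{lin} is an identity in $(h,\psi,\dot h,\dot\psi)$. It therefore holds in each degree.

Define $R$ by \eqref{Zeq}. It is a function series with $R_1=0$. Fix $n\ge2$ and $\rho\ge1$. Differentiate $R_n$ at a pair $(h,\psi)$ with spectrum in $\jb\eta\le\rho$, in a direction $(\dot h,\dot\psi)$ with spectrum in $\jb\xi\ge K_1n\rho$, where $K_1\gg K_0$. A partial sum of frequencies has size at most $n\rho$ if it omits $\xi$, and size $\sim|\xi|$ otherwise. So a cutoff \eqref{trunc} equals $1$ when the dotted function enters the argument of the truncated operator. It equals $0$ when the dotted function enters a coefficient.

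The differential of $R_n$ is thus the part of degree $n-1$ of the left side of \eqref{lin}. This part vanishes, because $\Lambda_*^2-\Lambda^2$ is supported in the unit ball.

By polarization, the symmetrized symbol of $R_n$, applied to fields $(h,\nabla\psi)$, vanishes where $\jb{\eta_i}>K_1n\max_{j\ne i}\jb{\eta_j}$ for some $i$. We may therefore multiply it by
\[
1-\sum_i\chi\Big(4K_1n\sum_{j\ne i}\jb{\eta_j}\big/\jb{\eta_i}\Big)
\]
without changing $R_n$. The new symbols are balanced.
\end{proof}

\subsection{Energy estimates}
Fix $\lambda\ge4$ and let
\[
w(\xi)=\big(\jb\xi/\jb{\xi/\lambda}\big)^{N-1/2},\qquad Y=w(D)Z .
\]
Then $w\le\min(\lambda,\jb\xi)^N$, and $|\partial^\alpha w|\lesssim\jb\xi^{-|\alpha|}w$ uniformly in $\lambda$. Since $w$ is bounded, the assumed regularity justifies the computations below.

Let $\M=wT_\cL w^{-1}$ and $\M'=wT_{\cL'}w^{-1}$. Put $\mathcal G=\M+\M^*$ and $\mathcal G'=2\M'$. Then
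\begin{gather}
(\partial_t+i\Lambda)Y=\M Y+\M'\bar Y+wR,\notag\\
\frac d{dt}\|Y\|_{L^2}^2=\Re\jb{\mathcal GY,Y}+\Re\jb{\mathcal G'\bar Y,Y}+2\Re\jb{w^2R,Z}.\label{dY}
\end{gather}
By \eqref{conj}, we have $\M+V\cdot\nabla\in\cO^{1/2}$ and $\mathcal G,\mathcal G'\in\cO^0$, uniformly in $\lambda$. The degree-one symbols $g,g'$ of $\mathcal G,\mathcal G'$ are supported in $\jb\eta\lesssim\jb\xi/K_0$. At $\eta=0$ the weights cancel and the cutoff is real. Hence $g(0;\xi)=0$, because $\cL+\cL^*$ is null.

\smallskip
\emph{Step 1: the balanced term.} By \eqref{S} and Lemma \ref{holder}(b),
\[
\|R\|_{L^2H^{2s-C}}+\|Z_{\ge2}\|_{L^2H^{s-C}}\lesssim\kappa^2,\qquad\|R_{\ge3}\|_{L^1H^{2s-C}}\lesssim\kappa^3,\qquad\|Z\|_{L^\infty H^{s-C}}\lesssim\kappa .
\]
Since $3s=2N+N/4$, these bounds control all of $\int_0^t\jb{w^2R,Z}$ except $\int_0^t\jb{R_2,w^2P_{>1}z}$.

Split $R_2$ into dyadic pieces with $\jb{\eta_1}\sim\jb{\eta_2}\sim\rho\ge1$. Each piece has a kernel of $L^1$ norm $O(\rho^C)$, so it is an average of products of translates of $\bu$. In the resulting triple products, the two largest frequencies are comparable and lie between a constant and $O(\rho)$. Lemma \ref{tri} with $\gamma=1$, \eqref{sharp} and \eqref{zsharp} bound the piece by $\rho^{C+2N-3s}\kappa^3$. Summing in $\rho$, we get
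\begin{equation}\label{Rbound}
\sup_{t\le T}\Big|\int_0^t\jb{w^2R,Z}\,dt'\Big|+\|wR\|_{L^2L^2}^2\lesssim\kappa^3 .
\end{equation}

\emph{Step 2: the normal form.} Insert \eqref{uz} in the terms of \eqref{dY} that contain $g$ and $g'$. Under the linear flow they oscillate like $e^{-it\Omega_\pm}$ and $e^{-it\Omega'_\pm}$, where
\begin{align*}
\Omega_\pm&=\pm\Lambda(\eta)+\Lambda(\xi)-\Lambda(\xi+\eta)=|\eta|\Big(\pm c(\eta)-e\cdot\int_0^1\nabla\Lambda(\xi+r\eta)\,dr\Big),\\
\Omega'_\pm&=\pm(e\cdot\eta)c(\eta)-\Lambda(\xi)-\Lambda(\xi+\eta).
\end{align*}
Regard $e\in\mathbb S^1$ as an independent variable, and restrict smoothly to a slightly enlarged region $\jb\eta\lesssim\jb\xi/K_0$. For large $K_0$, the large bracket has modulus at least $c(\eta)/2$ there, and $|\Omega'_\pm|\sim\jb\xi^{1/2}$. Also
\[
g(\eta;\xi)=|\eta|\,e\cdot\int_0^1(\nabla_\eta g)(r\eta;\xi)\,dr .
\]
Hence $ig\beta_\pm/\Omega_\pm$ and $ig'\beta_\pm/\Omega'_\pm$ are symbols of orders $0$ and $-\frac12$ that depend smoothly on $e$.

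Let $\cC$ and $\cC'$ be the corresponding operators with coefficients $z^\pm$, summed over the sign. Expand their symbols in Fourier series in $e$. This writes $\cC$ and $\cC'$ as sums of degree-one elements of $\cO^0$ and $\cO^{-1/2}$, with coefficients $R_\ell z^\pm$ and symbol bounds $O(\jb\ell^{-10})$. By Lemma \ref{holder}(a),
\[
E:=\|Y\|_{L^2}^2-\Re\jb{\cC Y,Y}-\Re\jb{\cC'\bar Y,Y}=(1+O(\kappa))\|Y\|_{L^2}^2 .
\]

Let $q\ge4$ and $\frac1p+\frac1q=\frac12$. For a large fixed $M$, put
\[
\Theta(t)=\sum_{\ell,\pm}\jb\ell^{-2}\|(\bu,R_\ell z^\pm)\|_{q,M}.
\]
By \eqref{S}, $\|\Theta\|_{L^p}\lesssim\sqrt q\,\kappa$. In $dE/dt$ the terms with $g$ and $g'$ cancel. Besides $2\Re\jb{w^2R,Z}$, three kinds of terms remain.

(i) Forms in $Y,\bar Y$ given by $\mathcal G_{\ge2}$, by $\mathcal G'_{\ge2}$, by products of $\cC$ or $\cC'$ with $\M'$, its conjugate or its adjoint, and by
\[
\cC\M+\M^*\cC=[\cC,\M]+\mathcal G\cC,\qquad\cC'\overline\M+\M^*\cC'\in[V\cdot\nabla,\cC']+\cO^0 .
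\]
All these operators have order $0$ and degree at least two. By Lemma \ref{holder}(a), they contribute $O(\Theta^2|Y|_p^2)$.

(ii) The two corrections with $R_\ell z^\pm$ replaced by $R_\ell\N^\pm$. On a dyadic annulus $|\eta|\sim\mu\le1$, the kernels of $R_\ell\nabla$ and $R_\ell\Lambda$ have $L^1$ norm $O(\jb\ell^2\mu)$, which is summable. So \eqref{zeq} and Lemma \ref{holder}(b) give $\|R_\ell\N^\pm\|_{q/2,M-C}\lesssim\jb\ell^2\Theta^2$. These terms are also $O(\Theta^2|Y|_p^2)$.

(iii) The two corrections with one $Y$ replaced by $wR$. They are
\[
\lesssim\Theta\|wR\|_{L^2}|Y|_p\le\Theta^2|Y|_p^2+\|wR\|_{L^2}^2 .
\]

Note that $\|Y(0)\|_{L^2}\lesssim\|z(0)\|_{H^N}$. Subtract from $E$ the time integrals estimated in \eqref{Rbound}, and add $\kappa^2$. We obtain a function $\tilde E$ with
\[
\tilde E\gtrsim\|Y\|_{L^2}^2+\kappa^2,\qquad\tilde E(0)\lesssim\kappa^2,\qquad\frac d{dt}\tilde E\lesssim\Theta^2|Y|_p^2,
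\]
uniformly in $q$ and $\lambda$.

\smallskip
\emph{Step 3: the choice of $q$.} Let $\theta=4/q$. H\"older's inequality gives $|Y|_p\lesssim\|Y\|_{L^2}^{1-\theta}|Y|_4^\theta$. By \eqref{S} and $w\le\lambda^N$, the $L^4_t$ norm of $|Y|_4$ is $O(\lambda^N\kappa)$. Thus $\frac d{dt}\tilde E^\theta\lesssim\theta\,\Theta^2|Y|_4^{2\theta}$. Since $\frac2p+\frac\theta2=1$, integration yields
\[
\tilde E(t)^\theta\le(C_N\kappa^2)^\theta\big(1+C_N\theta q\,\kappa^2\lambda^{2N\theta}\big).
\]
Here $\theta q=4$. Taking $\theta=1/\log\lambda$ and enlarging $C_N$, we find
\[
\|wZ(t)\|_{L^2}\lesssim\kappa\lambda^{C_N\kappa^2}.
\]

It remains to return to $z$. We have
\[
\Re Z=P_{>1}h+T_{\sqrt a}h,\qquad\Im Z=P_{>1}\Lambda\psi+T_J\Lambda\psi-T_{SB}h .
\]
By \eqref{conj} and Lemma \ref{holder}(a), the three truncated operators have orders $0,0,\frac12$ and size $O(\kappa)$. Absorbing them, first for $h$ and then for $\Lambda\psi$, gives
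\[
\|wh\|_{L^2}+\|w\Lambda\psi\|_{H^{-1/2}}\lesssim\|wZ\|_{L^2}+\|z\|_{L^2}.
\]
Hence $\|P_\lambda z\|_{L^2}\lesssim\kappa\lambda^{1-N+C_N\kappa^2}$. This proves \eqref{energy}.

\subsection{Dispersive estimates}
For $\lambda\gtrsim1$, interpolation between \eqref{energy} and the $L^4$ estimate gives
\[
\|P_\lambda z\|_{L^6L^3}\le\|P_\lambda z\|_{L^\infty L^2}^{1/3}\|P_\lambda z\|_{L^4L^4}^{2/3}\lesssim\kappa\lambda^{C-5N/6}.
\]
The same holds after applying a multiplier of size $O(\jb\xi^{1/2})$. Use Lemma \ref{holder}(b) with exponents $(3,6)$ and $(3,12,12)$. The matching time exponents are $(6,3)$ and $(6,\frac{12}5,\frac{12}5)$. We obtain
\[
\|\N\|_{L^2H^{4N/5+1}}\lesssim\kappa^2,\qquad\|\N_{\ge3}\|_{L^1(H^s\cap\dot H^{-1})}\lesssim\kappa^3 .
\]
So the Duhamel integral of $\N_{\ge3}$ is $O(\kappa^3)$ in $X$.

It remains to estimate $P_{>1}\B_{[0,T]}(z,z)$. Let $\nu\gtrsim1$ be the output frequency and $\lambda$ the larger input frequency.

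If $\lambda\sim\nu$, apply Lemma \ref{tri} with that input, divided by $\lambda^{1/2-s}\kappa$, as $v_2$. Since $4N/5=s+N/20$, the bounds above allow $\gamma=\min(1,\lambda^{-N/20})$. By \eqref{sharp} and \eqref{zsharp}, the $U$ norm of this piece is $\lesssim\lambda^{C-s-N/100}\kappa^2$.

If $\lambda\gg\nu$, the test wave is the low-frequency factor, and \eqref{tri2} gives $\lambda^{C-2s}\kappa^2$. Both bounds are summable against $\nu^s$. This proves \eqref{reduce} and Proposition \ref{apriori}.

\subsection{Comparison with KP-II}
For $f\in X_0$, set
\[
\T f(t)=P_{\le1}e^{-it\Lambda}S_\e f(\e^3t).
\]
Since $\|S_\e g\|_{L^2}=\e^{1/2}\|g\|_{L^2}$, we have $\|P_\lambda\T f\|_U\lesssim\e^{1/2}\sum_{\nu\lesssim\lambda/\e}\|P^0_\nu f\|_{U^2}$. By Schur's test,
\begin{equation}\label{T}
\|\T f\|_X\lesssim\|f\|_{X_0}\qquad\text{uniformly in }\e .
\end{equation}
Call $g$ \emph{regular} if $\hat g\in C_c^\infty(\{\xi_1\ne0\})$. Step functions with regular values are dense in $X_0$. For them $\|\T f\|_{\tilde X}=O(\e^{1/4})$. Hence
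\begin{equation}\label{Tsmall}
\|\T f\|_{\tilde X}\to0\qquad\text{for every }f\in X_0 .
\end{equation}
If $g$ is regular, \eqref{disp} gives a bound that is uniform in $\e$:
\begin{equation}\label{gdecay}
\|e^{-i\tau\Lambda_\e}g\|_{L^\infty}\lesssim\jb\tau^{-1}.
\end{equation}

\begin{lem}[Consistency]\label{consist}
For every $f\in X_0$,
\[
\lim_{\e\to0}\,\sup_{T>0}\big\|P_{\le1}\B_{[0,T]}(\T f,\T f)-\T\B^0_{[0,\e^3T]}(f,f)\big\|_X=0 .
\]
\end{lem}

\begin{proof}
By Corollary \ref{bilX}, \eqref{bil0}, \eqref{T} and density, we may assume that $f$ is a regular constant $g$, provided we allow an arbitrary bounded interval of integration. In the variable $\tau$, the first integrand is
\[
n_\e(\tau)=\e^{-3}e^{i\tau\Lambda_\e}S_\e^{-1}\N_2(S_\e e^{-i\tau\Lambda_\e}g).
\]
Let $n_0$ be the integrand of $\B^0$, and put $|\xi|_\e=|(\xi_1,\e\xi_2)|$.

Each term of $n_\e$ is a multiplier of size $O(|\xi|_\e)$ applied to a product of two free waves. The Fourier transform of the product is bounded and supported in a fixed compact set. By \eqref{gdecay}, the product is $O(\jb\tau^{-1})$ in $L^2$. Its part in $|\xi|_\e\sim\nu$ therefore has $L^2$ norm
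\[
\lesssim\min(\nu^{1/2},\jb\tau^{-1})\le\nu^{1/8}\jb\tau^{-3/4}.
\]
By \eqref{res}, the corresponding part of $n_\e$ has time frequencies of size $\gtrsim\nu$. By \eqref{osc}, it contributes $O(\nu^{-1/2}\cdot\nu^{-1/2}\cdot\nu\cdot\nu^{1/8})$ to the $X$ norm. The same argument applies to $n_0$ in $X_0$, with $|\xi_1|$ in place of $|\xi|_\e$. So for $\e\le\nu_0$, the outputs $|\xi_1|\le\nu_0$ contribute $O(\nu_0^{1/8})$.

Fix $\nu_0$ and consider the outputs $|\xi_1|\ge\nu_0$. Split both inputs $g$ and the output with $\Pi_\pm$, and let $\iota_1,\iota_2,\iota_0$ be the three signs. By \eqref{expand}, whether or not the inputs are conjugated, the phase is
\[
\e^{-2}\big(\iota_0\xi_1-\iota_1\eta_1-\iota_2(\xi_1-\eta_1)\big)+O(1).
\]
If the signs are not all equal, this has size $\gtrsim_{\nu_0}\e^{-2}$, and \eqref{osc} gives a contribution $O_{\nu_0}(\e)$.

If the signs are equal, the phase converges to the KP-II phase. The rescaled symbols of \eqref{N2} converge to those of
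\[
-\partial_1(h\,\partial_1\psi)-\tfrac i2|D_1|(\partial_1\psi)^2 .
\]
For sign $\pm$ we have $h=\zeta_\pm$ and $\partial_1\psi=\pm\zeta_\pm$ in the limit, and $i|D_1|\Pi_\pm=\pm\partial_1\Pi_\pm$. The limit is thus $\mp\frac32\Pi_\pm\partial_1(\zeta_\pm^2)$. So these terms converge to $n_0$ for each $\tau$, and in $L^2L^2$ by dominated convergence. Their time frequencies, like those of $n_0$, have size $\gtrsim\nu_0$. Apply \eqref{osc} to the difference, and then let $\nu_0\to0$.
\end{proof}

\begin{lem}[Stability]\label{stable}
Let $f\in X_0$. There is a finite partition of $[0,\infty)$ into intervals $I_j$, independent of $\e$, with the following property. If $\e$ is small, $I$ is a bounded interval and $\e^3I$ lies in some $I_j$, then
\[
\|P_{\le1}\B_I(\T f,v)\|_X\le\tfrac18\|v\|_X\qquad\text{for all }v\in X .
\]
\end{lem}

\begin{proof}
By Corollary \ref{bilX}, \eqref{T} and density, it suffices to obtain the constant $\frac1{16}$ for a step function with regular values. We choose a partition that refines its steps. So we may replace $\T f$ by a free wave $W=\T g$ with $g$ regular. It has frequency $\sim\e$, and $\|W\|_V\lesssim\e^{1/2}$, $\|W\|_{L^\infty}\lesssim\e^2$. Let $\|v\|_X=1$, and let $K$ be large.

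Consider first the part of $v$ with frequencies $\lambda\ge K\e$. Here $W$ is the low-frequency factor in Lemma \ref{tri}, and $Q_{\ge L}W=0$. The bracket in \eqref{tri1} is then $\lesssim\lambda^{-1}(\e/\lambda)^{3/10}$. As in Corollary \ref{bilX}, the contribution is $O(K^{-3/10})$. Fix $K$ so that it is less than $\frac1{32}$.

For the rest of $v$, all frequencies are $\lesssim K\e$. If $\e^3I$ has length at most $l$, the $L^1\dot H^{-1/2}$ norm of the integrand is
\[
\lesssim(K\e)^{1/2}\cdot\e^{-3}l\cdot\e^2\cdot(K\e)^{1/2}=Kl .
\]
If $\e^3I\subset[2\tau_*,\infty)$, replace $W$ by $\tilde W=(1-\chi(\e^3t/\tau_*))W$. By \eqref{gdecay},
\[
\|\tilde W\|_{L^6L^3}+\e^{-3/2}\|\D\tilde W\|_{L^2L^2}\lesssim\e^{1/2}\tau_*^{-1/6}.
\]
In each nonzero interaction, one of the other two factors has frequency $\sim_K\e$. So Lemma \ref{tri} applies with $v_2=\e^{-1/2}\tilde W$ and $\gamma=\tau_*^{-1/6}$. With \eqref{tri2}, it gives $O_K(\tau_*^{-1/30})$. Choose $\tau_*$ large, and divide $[0,2\tau_*]$ into intervals of small length $l$.
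\end{proof}

\subsection{Well-posedness and scattering}
We use the following consequence of the local theory \cite[Theorem 4.16]{L}. If $k$ is a large integer and $\|z(0)\|_{H^k}$ is small enough, there is a unique solution $z\in C([0,t_k];H^{k-3})$, where $t_k>0$ depends only on $k$. We take $k=N-2$.

Set $f^0(\tau)=f^0(0)$ for $\tau<0$, so that $f^0\in X_0$ by \eqref{f0}. The data are
\[
f^\e(0)=\zeta_0+i\e^2\Lambda_\e(D)\psi_0,\qquad f^0(0)=\zeta_0+i|D_1|\psi_0 .
\]
Since $\e^2\Lambda_\e\le|\xi|_\e$, dominated convergence gives
\begin{equation}\label{data0}
\|z(0)\|_{H^N}+\|z(0)-\T f^0(0)\|_{H^s\cap\dot H^{-1/2}}+\|f^\e(0)-f^0(0)\|_{L^2}\to0 .
\end{equation}

Suppose the solution exists on $[0,T]$. Let $W$ be $\T f^0$ stopped at $T$, and put $v=z-W$. Below, $o(1)$ refers to $\e\to0$ and is uniform in $T$. By \eqref{Tsmall} and \eqref{data0}, $\kappa\lesssim\|v\|_X+o(1)$. So Proposition \ref{apriori} applies as long as $\|v\|_X$ is small. Combining \eqref{reduce}, \eqref{data0}, Lemma \ref{consist} and Corollary \ref{bilX}, we get
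\[
v=2P_{\le1}\B_{[0,T]}(W,v)+r,\qquad\|r\|_X\lesssim\|v\|_X^2+o(1).
\]
Let $v^j$ be $v$ stopped at the right endpoint of $\e^{-3}I_j$. By Lemma \ref{stable},
\[
\|v^j\|_X\le\|r\|_X+\tfrac14\sum_{i\le j}\|v^i\|_X .
\]
The number of intervals depends only on $f^0$. Induction on $j$ therefore gives
\[
\|v\|_X\le C(f^0)\big(\|v\|_X^2+o(1)\big).
\]

The norm $\|v\|_X$ is $o(1)$ at $T=0$. It is continuous in $T$, since $\D z$ and $\D\T f^0$ are locally integrable with values in $H^s\cap\dot H^{-1/2}$. A continuity argument gives
\begin{equation}\label{close}
\|z-W\|_X=o(1)
\end{equation}
throughout the interval of existence. Then $\kappa=o(1)$, and \eqref{energy} gives $\|z\|_{L^\infty H^{N-2}}=o(1)$. The local theory continues the solution for all time.

By \eqref{T} and \eqref{close}, $\|z\|_X$ is bounded uniformly in $T$ and $\e$. So $e^{it\Lambda}z$ is bounded and has finite $2$-variation in $H^s\cap\dot H^{-1/2}$. It therefore has a limit there as $t\to\infty$. Interpolation with the $H^{N-2}$ bound gives continuity and convergence in $H^{N-3}$. This proves Theorem \ref{thm2}.

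\section{Proof of Theorem \ref{thm3}}

We have $\|S_\e g\|_{\dot H^{-1/2}}\gtrsim\|g\|_{H^{-1/2}}$, because $|\xi|_\e\le|\xi|$. Also $f^0$ is bounded in $L^2$, so the part removed by $P_{\le1}$ tends to zero in $H^{-1/2}$. Hence \eqref{close} and time reversal give
\begin{equation}\label{weak}
\sup_{\tau\in\R}\|f^\e(\tau)-f^0(\tau)\|_{H^{-1/2}}\to0 .
\end{equation}

The Hamiltonian $\|h\|_{L^2}^2+\jb{G(h)\psi,\psi}$ is conserved. By \eqref{G}, it equals $(1+O(\|h\|_{W^{1,\infty}}))\|z\|_{L^2}^2$. The norm $\|f^0\|_{L^2}$ is conserved too. So Theorem \ref{thm2} and \eqref{data0} imply
\[
\sup_\tau\big|\|f^\e(\tau)\|_{L^2}-\|f^0(\tau)\|_{L^2}\big|\to0 .
\]
By \eqref{weak}, boundedness in $L^2$ and the compactness in \eqref{f0}, we also have $\sup_\tau|\jb{f^\e-f^0,f^0}|\to0$. Now \eqref{limit} follows from
\[
\|f^\e-f^0\|_{L^2}^2=\|f^\e\|_{L^2}^2-\|f^0\|_{L^2}^2-2\Re\jb{f^\e-f^0,f^0}.
\]

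Finally, with $\tau=\e^3t$,
\[
S_\e^{-1}h(t)=\Re\,e^{-i\tau\Lambda_\e}f^\e(\tau),\qquad
\sum_\pm\zeta_\pm(\tau,x_1\mp\e t,x_2)=\Re\,e^{-i\tau(\e^{-2}|D_1|+\omega(D))}f^0(\tau).
\]
For $|t|\le T_\e$, the two phases differ by $O(\e^5T_\e)=o(1)$ on compact subsets of $\{\xi_1\ne0\}$, by \eqref{expand}. Together with \eqref{limit} and \eqref{f0}, this proves \eqref{limit2}.

\section{Appendix}

\subsection{Multilinear series}
In this section $\eta=(\eta_1,\dots,\eta_n)\in(\R^2)^n$. Put $\sigma=\sum\eta_j$ and $[\eta]=\prod2\jb{\eta_j}$. Then
\begin{equation}\label{peetre}
2\jb\sigma\le[\eta]\quad(n\ge1),\qquad\jb{\xi+\sigma}^{\pm1}\le\jb\xi^{\pm1}[\eta].
\end{equation}
The class $\cO^r$ consists of the series $A=\sum_{n\ge0}A_n$, with
\[
A_nf(x)=\int e^{ix\cdot(\xi+\sigma)}a_n(\eta;\xi)\big(\hat\bu(\eta_1),\dots,\hat\bu(\eta_n)\big)\hat f(\xi)\,d\eta\,d\xi,
\]
such that for every $K$ there are $C_K$ and $M_K$ with
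\[
|\partial_\eta^\beta\partial_\xi^\alpha a_n|\le C_K\jb\xi^{r-|\alpha|}[\eta]^{M_K}\qquad\text{for all }n\text{ and }|\alpha|+|\beta|\le K .
\]
Symbols may be operator-valued, and further real fields may be adjoined to $\bu$. We call $A$ \emph{null} if $a_0=0$ and $a_1(0;\xi)=0$.

A \emph{function series} $F=\sum_{n\ge1}F_n$ is defined in the same way, without $f$ and $\xi$. It is \emph{balanced} if $F_1=0$ and, on the support of its $n$th symbol, the two largest of the $\jb{\eta_j}$ have ratio $O(n^2)$.

\begin{lem}\label{calc}
Let $A\in\cO^r$ and $A'\in\cO^{r'}$.
\begin{enumerate}
\item[(a)] $AA'\in\cO^{r+r'}$, and it is null if either factor is. Also $A^*\in\cO^r$, and it is null if $A$ is.
\item[(b)] If $A$ and $A'$ are scalar, then $[A,A']$ is a null element of $\cO^{r+r'-1}$.
\item[(c)] If $r=0$, $A_0=0$ and $|c_j|\le1$, then $\sum c_jA^j\in\cO^0$.
\item[(d)] If $F$ is a function series, then so is $AF$, and multiplication by $F$ lies in $\cO^0$. Substituting a function series for one copy of $\bu$ preserves both classes.
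\end{enumerate}
\end{lem}

\begin{proof}
The product has symbols $a_n(\eta;\xi+\sigma')a'_{n'}(\eta';\xi)$, and the adjoint has symbols $a_n(-\eta;\xi+\sigma)^*$. With \eqref{peetre}, this gives (a). Part (d) follows in the same way. Powers of $n$ are absorbed by $[\eta]\ge2^n$.

The commutator has symbols
\[
a_n(\eta;\xi+\sigma')a'_{n'}(\eta';\xi)-a'_{n'}(\eta';\xi+\sigma)a_n(\eta;\xi).
\]
These vanish when $\sigma=\sigma'=0$, and the mean value theorem gives (b).

In (c), the symbol of degree $n$ is a sum of at most $2^n$ products, each with at most $n$ factors. Taking $K$ derivatives produces at most $n^K$ terms from each product. Each term is bounded by $C_K^n\jb\xi^{-|\alpha|}[\eta]^{M_K+K}$. The factors depending on $n$ are absorbed into a power of $[\eta]$.
\end{proof}

Fix a large constant $K_0$. For $A\in\cO^r$, let $T_A$ be the series with no term of degree zero and with symbols
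\begin{equation}\label{trunc}
\chi\Big(K_0\sum_j\jb{\eta_j}\big/\jb\xi\Big)\,a_n(\eta;\xi),\qquad n\ge1 .
\end{equation}
Let $w$ be the weight of Subsection 4.2, or that weight times $\jb\xi^{-1/2}$. Where the cutoff differs from $1$, we have $\jb\xi\lesssim[\eta]$. Where it is nonzero, $w(\xi+\sigma)/w(\xi)-1$ satisfies the bounds of order $-1$ with $M_K=1$. Hence
\begin{equation}\label{conj}
wT_Aw^{-1}-A_{\ge1}\in\cO^{r-1}\qquad\text{uniformly in }\lambda .
\end{equation}
Here $N$ affects only the constants $C_K$. These influence the exponents $M_K$ only in Lemma \ref{calc}(c), which is applied only to series independent of $N$. So all exponents $M$ are independent of $N$.

\begin{lem}\label{DN}
The operator $G(h)$ is a self-adjoint element of $\cO^1$ with $G_0=\Lambda^2$, and $G(h)\psi$ is the divergence of a function series. Consequently \eqref{zeq} holds. For $A\in\cO^r$, the time derivative $\partial_tA$ along \eqref{WW} is a null element of $\cO^r$.
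\end{lem}

\begin{proof}
Flatten the fluid domain by $y=y'+(1+y')h$, with $-1<y'<0$. The Dirichlet form acquires the matrix $1+\mathsf Q$, where
\[
\mathsf Q=\begin{pmatrix}h\,\mathrm{Id}&-(1+y')\nabla h\\-(1+y')\nabla h^T&\dfrac{(1+y')^2|\nabla h|^2-h}{1+h}\end{pmatrix}.
\]
Let $\mathsf E\psi$ be the gradient of the harmonic extension in the flat strip. Let $\mathsf P$ be the orthogonal projection onto gradients of $H^1$ functions vanishing at $y'=0$. The flattened potential has gradient $\Xi$ with $(1-\mathsf P)\Xi=\mathsf E\psi$ and $\mathsf P(1+\mathsf Q)\Xi=0$. So $\Xi=(1+\mathsf{PQ})^{-1}\mathsf E\psi$, and Green's formula gives
\begin{equation}\label{G}
G(h)=\Lambda^2+\mathsf E^*\mathsf Q(1+\mathsf{PQ})^{-1}\mathsf E,\qquad\mathsf E^*\mathsf E=\Lambda^2 .
\end{equation}

Regard these operators as acting on functions of $x$ with values in $L^2(-1,0)^3$. With $d_\xi=(i\xi,\partial_{y'})$, the symbols are
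\[
\mathsf E(\xi)=d_\xi\frac{\cosh((1+y')|\xi|)}{\cosh|\xi|},\qquad\mathsf P(\xi)=d_\xi(d_\xi^*d_\xi)^{-1}d_\xi^* .
\]
The first is smooth, has order $\frac12$, and vanishes at $\xi=0$. So $\mathsf E=\tilde{\mathsf E}\nabla$ with $\tilde{\mathsf E}\in\cO^{-1/2}$.

For the second, fix $\xi_0$ and give $\{v\in H^1(-1,0):v(0)=0\}$ the norm $\|d_{\xi_0}v\|_{L^2}\gtrsim\jb{\xi_0}\|v\|_{L^2}$. Then $d_\xi$ is affine in $\xi$, is isometric at $\xi_0$, and has slope $O(\jb{\xi_0}^{-1})$. Hence $\|\partial^\alpha\mathsf P(\xi_0)\|\lesssim\jb{\xi_0}^{-|\alpha|}$.

Lemma \ref{calc} now proves the assertions on $G(h)$. It follows that $\partial_t\bu$ is a function series whose linear symbol vanishes at zero frequency. This gives the last assertion.
\end{proof}

\subsection{Pseudo-product law}
Let $\Box_k$, $k\in\mathbb Z^2$, be a smooth partition of frequency space into unit boxes. Define
\[
\|f\|_{q,m}=\sum_k\jb k^m\|\Box_kf\|_{L^q},\qquad|f|_p=\Big(\sum_k\|\Box_kf\|_{L^p}^2\Big)^{1/2}.
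\]
Then $|f|_2\sim\|f\|_{L^2}$ and $\|f\|_{H^m}+\|f\|_{\infty,m}\lesssim\|f\|_{2,m}\lesssim\|f\|_{H^{m+2}}$.

\begin{lem}\label{holder}
Given a series, there is $M$, depending only on its exponent $M_4$, such that the following holds when $\|\bu\|_{H^{M+2}}$ is small. The constants are independent of the Lebesgue exponents, which lie in $[1,\infty]$.
\begin{enumerate}
\item[(a)] If $A\in\cO^0$, $d\in\{1,2\}$ and $\frac dq+\frac1{p_1}+\frac1{p_2}=1$, then
\[
|\jb{A_{\ge d}f,g}|\lesssim\|\bu\|_{q,M}^d|f|_{p_1}|g|_{p_2}.
\]
For the single term $A_d$, no smallness is needed.
\item[(b)] If $F$ is a function series, $1\le d\le3$, $m\ge0$ and $\frac1q=\sum_{j\le d}\frac1{q_j}$, then
\[
\|F_{\ge d}\|_{q,m}\lesssim\|\bu\|_{q_1,m+M}\prod_{j=2}^d\|\bu\|_{q_j,M}.
\]
If $F$ is balanced and $d\ge2$, then also $\|F_{\ge d}\|_{q,2m}\lesssim\prod_{j\le d}\|\bu\|_{q_j,m+M}$.
\end{enumerate}
\end{lem}

\begin{proof}
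For (a), decompose $f$, $g$ and the first $d$ coefficients into boxes, and freeze the frequencies of the other coefficients. The localized symbol is a function of at most six real variables with four bounded derivatives. Its kernel thus has $L^1$ norm $O([\eta]^{M_4})$, and H\"older's inequality applies.

Once the coefficients are localized, each box of $f$ interacts with $O(1)$ boxes of $g$, and conversely. Sum these boxes by Cauchy--Schwarz, and the coefficient boxes in $\ell^1$. Each frozen coefficient costs a factor $O(\|\bu\|_{H^{M+2}})$, so the sum over $n$ converges.

For (b), decompose all $n$ factors into boxes. Keep the $d$ factors with the largest boxes, $|k_1|\ge\dots\ge|k_d|$, and freeze the frequencies of the others. There are at most $n^d$ choices. The output then meets $O(1)$ boxes $k$, with $\jb k\lesssim n\jb{k_1}$. In the balanced case, $\jb k^2\lesssim n^4\jb{k_1}\jb{k_2}$. The same kernel bound gives the result, since powers of $n$ do not affect convergence.
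\end{proof}

\end{document}
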